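\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}
\usepackage[margin=1.2in]{geometry}

\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Conj}[Thm]{Conjecture}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\BB}{\mathbb{B}}

\title{A Knotted Klein Bottle with Four Critical Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a Klein bottle in $S^4$ that has four critical points and is topologically, but not smoothly, unknotted. In view of a theorem of Bleiler and Scharlemann, four is therefore the least number of critical points of a smoothly knotted surface in $S^4$.
\end{abstract}

\maketitle

\section{Introduction}

Scharlemann \cite{sch} and Bleiler and Scharlemann \cite{bs} show that a sphere or projective plane in $S^4$ with very few critical points must be standard. All surfaces in this introduction are smooth, closed and connected. We say that a surface \textbf{has $n$ critical points} if the standard height function on $S^4$ restricts to a Morse function on it with exactly $n$ critical points. An orientable surface is \textbf{unknotted} if it bounds a smooth handlebody, and a nonorientable one is unknotted if it is smoothly isotopic to a connected sum of standard projective planes. Any other surface is \textbf{knotted}.

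\begin{Thm}[\cite{sch,bs}]
\label{known}
A $2$-sphere in $S^4$ with at most four critical points is unknotted, and so is a projective plane with three critical points.
\end{Thm}

The only other surfaces with at most four critical points are tori and Klein bottles with one minimum, two saddles and one maximum. It has remained open whether these must be unknotted; the case of the torus is Problem 4.30 in Kirby's list \cite{kirby}. Such a Klein bottle has knot group $\Z/2$, so it is topologically unknotted by work of Conway, Orson and Powell \cite[Theorem A]{cop}. A knotted example must therefore be exotic.

Exotic surfaces in $S^4$ were found in nonorientable genus $10$ by Finashin, Kreck and Viro \cite{fkv}, in genus $6$ by Finashin \cite{fin}, in genus $5$ by Mati\'c, \"Ozt\"urk, Reyes, Stipsicz and Urz\'ua \cite{morsu}, and in genus $1$ by Miyazawa \cite{miy}. Each of these needs at least five critical points, by the Morse inequalities or by Theorem \ref{known}. One dimension higher, Kim, Nahm and Tatsuoka \cite{knt} recently found knotted $3$-spheres in $S^5$ with four critical points. We settle the question for Klein bottles.

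\begin{Thm}
\label{mainthm}
There is a Klein bottle in $S^4$ with four critical points that is topologically unknotted and smoothly knotted. Its cross section between the two saddles is a two-bridge knot of determinant $85$.
\end{Thm}

The example comes from an unknotted Klein bottle by twisted rim surgery \cite{fsrim,kim} with a trefoil. We remove its extra critical points by band slides and a symmetry supplied by Gabai's work on knots in solid tori. Theorems \ref{known} and \ref{mainthm} together give:

\begin{Thm}
The least number of critical points of a knotted surface in $S^4$ is four. \qed
\end{Thm}

\section{The Main Argument}

We build surfaces from loops of rational tangles. Identify the boundary $S$ of a $3$-ball $\BB$ with the quotient of $\R^2/2\Z^2$ by $\pm1$, and let $Q\subset S$ be the image of $\Z^2$. Our tangles lie in $\BB$ and have boundary $Q$, and $T*A$ is the result of a band move along $A$ on the tangle $T$. A \textbf{slope} is a primitive vector of $\Z^2$ up to sign, and we put $\Delta(r,s)=|\det(r,s)|$. There are two straight arcs of each slope $s$ joining points of $Q$. Pushing them into $\BB$ gives the rational tangle of slope $s$, whose branched double cover is a solid torus with meridian $s$. An orientation-preserving diffeomorphism of $(S,Q)$ acts on slopes through $PSL_2(\Z)$, and the two half twists about an arc of slope $s$ act by $x\mapsto x\pm\det(s,x)s$.

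A band move lifts to an integral surgery. If $n$-surgery on a knot of winding number $w$ turns a solid torus with meridian $m$ and longitude $\ell$ into another solid torus, then the new meridian is
\begin{equation}
\label{meridian}
nm+w^2\ell
\end{equation}
by a homology calculation \cite[Lemma 3.3]{gordon}. In particular, if two rational tangles differ by one band move, their slopes satisfy $\Delta(r,s)=w^2$.

A \textbf{cobordism} between tangles is a surface $C\subset\BB\times[0,1]$ meeting $S\times[0,1]$ in $Q\times[0,1]$. We consider cobordisms up to diffeomorphisms fixing $S\times[0,1]$. Write $\overline C$ for $C$ run backwards. For a mapping class $g$ of $(S,Q)$, write $g(C)$ for the image of $C$ under an extension of $g$ to $\BB$. A diffeomorphism of a rational tangle that fixes $S$ is isotopic to the identity through such diffeomorphisms, as one sees by cutting along the disc that separates the strands. Hence the composite $CC'$, read from left to right, is well defined whenever $C$ ends and $C'$ begins at rational tangles of the same slope. Likewise, if $C$ begins and ends at the same slope, we can glue its ends together and attach $(S\times D^2,Q\times D^2)$. The result is a closed surface in $S^4=(\BB\times S^1)\cup(S\times D^2)$, the \textbf{closure} of $C$. It is well defined up to diffeomorphism of $S^4$, and it is unchanged by cyclic permutation of a composite.

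We count critical points with the following lemma. The cancellation in its proof is the one used to unknot spheres by Donald \cite[Corollary 2.5]{donald} and McDonald \cite{mcdonald}.

\begin{Lem}
\label{crit}
Suppose four band moves pass through rational tangles of slopes $r_0,r_1,r_2,r_3,r_0$, where $\Delta(r_0,r_1)=\Delta(r_0,r_3)=1$ and $p=\Delta(r_0,r_2)$ is odd. Then their closure can be taken to be a Klein bottle with four critical points whose middle cross section is a two-bridge knot of determinant $p$. If $p=1$, it is unknotted.
\end{Lem}

\begin{proof}
View $S^4$ as $\partial(\BB\times[0,1]^2)$. Place the four band moves over the left side of the square and the product cobordism over the other three sides, and use the vertical coordinate as height. Over the top and bottom sides we see two boundary-parallel discs in a $4$-ball. The cross sections in between are unions of the tangle of slope $r_i$ with the mirror image of the tangle of slope $r_0$. In order, they are a two-component unlink, an unknot, a two-bridge knot of determinant $p$, an unknot, and a two-component unlink.

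A band move from the two-component unlink to the unknot is trivial \cite{sch}. The first saddle therefore cancels a minimum, and the last saddle cancels a maximum. The two remaining bands take knots to knots, so the surface is a Klein bottle. If $p=1$, the middle cross section is unknotted and splits the surface as a connected sum of two projective planes with three critical points. These are unknotted by Theorem \ref{known}.
\end{proof}

Two kinds of band move will recur. For the first, draw the rational tangle of slope $r$ as two parallel segments in a plane, and call the planar arc joining them its \textbf{core arc}. If $\Delta(r,s)=1$, either arc of slope $s$ can be pushed onto the core arc with its ends sliding along the tangle. The band given by this arc times an interval, in a collar of $S$, produces slope $s$. Adding $j$ half twists to the band produces slope $s+jr$, for a suitable sense of twisting. So whenever $\Delta(r,r')=1$, exactly one band along the core arc leads from $r$ to $r'$. We call its cobordism \textbf{elementary}, and we denote every elementary cobordism by $E$, since it is determined by its ends. Both $\overline E$ and $g(E)$ are elementary.

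For the second kind, let $h$ be a half twist of either sign about an arc in $S$. There is a cobordism $W(h)$ from any tangle $T$ to $h(T)$, which inserts a crossing in a collar of $S$ by one band move along that arc. Equivalently, it is a braided surface with one simple branch point \cite{rudolph}. If $T$ is rational of slope $r$ and the arc has slope $s$ with $\Delta(r,s)=1$, then $W(h)$ is elementary. We have $\overline{W(h)}=W(h^{-1})$ and $g(W(h))=W(ghg^{-1})$. Because $W(h)$ is supported in a collar, $C\,W(h)=W(h)\,h(C)$ for every $C$. This gives the band slide
\begin{equation}
\label{slide}
W(h_1)\,W(h_2)=W(h_1^{-1}h_2h_1)\,W(h_1).
\end{equation}

We now describe the example. Let $a$ and $d$ be the two arcs of slope $(1,0)$, where $a$ joins $(0,0)$ to $(1,0)$ and $d$ joins $(0,1)$ to $(1,1)$. Let $h$ be the half twist about $a$ and $f$ the half twist about $d$ that act on slopes by
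\[
h(x,y)=(x+y,y),\qquad f(x,y)=(x-y,y).
\]
Let $e$ be the arc of slope $(1,2)$ with the same endpoints as $a$. Then $a\cup e$ is a simple closed curve that crosses $d$ once. We may therefore make $\BB$ a round ball of radius $5$ in which $a\cup e$ is the equator, $a$ is short, and $d$ runs from pole to pole through the antipode of the midpoint of $a$. For $X\subset S$, let $X\times I$ denote the set of points with direction in $X$ and radius in $I$. Put a rational tangle $R$ of slope $(2,3)$ in the unit ball, and define $T=k\cup o$, where
\[
k=R\cup(a\times\{1\})\cup(\partial d\times[1,5]),\qquad
o=(a\times\{4\})\cup(\partial a\times[4,5]).
\]
Since $\Delta((2,3),(1,0))=3$, the arc $k$ is tied in a trefoil.

Let $A=a'\times[1,4]$, where $a'$ is the middle third of $a$. This band joins $k$ to $o$, and $T*A$ has slope $(2,3)$. Let $\tau$ be the diffeomorphism that rotates the spheres of radius between $2$ and $3$ about the polar axis, through an angle increasing from $0$ to $2\pi$. It fixes $S$ and preserves $T$. The band $\tau(A)$ spirals once around the annulus $(a\cup e)\times[1,4]$. Slide its feet to opposite outer thirds of $a$, so that it makes slightly less than a full turn and misses $A$. Call the result $B_0$, and let $B_j$ be $B_0$ with $j$ half twists added.

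The tangle $T*B_0$ is equivalent to $\tau(T*A)$, so it has slope $(2,3)$. Twists in the band can be pushed out to $S$ along the strip $B_0\cup(a\times[4,5])$, where they become half twists about $a$. We choose their sense so that $T*B_j$ has slope $(2-3j,3)$.

Next consider $B_0$ as a band on $T*A$. Widening $a'$ to $a$ makes $T*A$ radial outside the unit ball, and $B_0$ becomes a diagonal strip in the rectangle $e\times[1,4]$. It is thus isotopic to $e$ times an interval. As $\Delta((2,3),(1,2))=1$, each $B_j$ is an elementary band on $T*A$, and $T*A*B_j$ is rational of slope $(1,2)\pm j(2,3)$, with a sign independent of $j$. For $j=2$ the two candidates are $(5,8)$ and $(3,4)$, whose distances from the slope $(-4,3)$ of $T*B_2$ are $47$ and $25$. Only the second is a square. We conclude that the band $A$ defines cobordisms
\[
D_j\colon\ T*B_j\longrightarrow T*A*B_j\qquad\text{from slope $(2-3j,3)$ to slope $(2j-1,3j-2)$.}
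\]

These satisfy
\begin{equation}
\label{trade}
W(h^{\pm1})\,D_j=D_{j\pm1}\,E.
\end{equation}
Indeed, we can change $B_{j\pm1}$ into $B_j$ by a band move along its cocore. This move is disjoint from $A$, so the two can be done in either order. If it is done before $A$, the cocore slides out to $a$ along the strip above, and the move is $W(h^{\pm1})$. If it is done after $A$, the cocore is dual to an elementary band. It is then the core arc of $T*A*B_{j\pm1}$, and the move is elementary.

Our surface $\Sigma$ is the closure of
\begin{equation}
\label{loop}
D_2\,E\,W(f)\,W(f)\colon\qquad(-4,3)\to(3,4)\to(2,3)\to(-1,3)\to(-4,3).
\end{equation}

\begin{Prop}
\label{knotted}
The surface $\Sigma$ is a knotted Klein bottle.
\end{Prop}

\begin{proof}
We first identify $\Sigma$ as a twisted rim surgery. The cobordism $E$ in \eqref{loop} undoes the band $B_2$. Since $A$ and $B_2$ are disjoint, we may undo $B_2$ before attaching $A$. The two bands of $W(f)W(f)$ can be placed near $d\times[2,3]$, away from $A$, so they too can be done before $A$. The loop becomes
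\[
T*B_2\longrightarrow T\longrightarrow T'\longrightarrow T'*A,
\]
where $T'$ is $T$ with a full twist of the two polar strands along $d$.

Let $\rho$ rotate the spheres of radius between $2$ and $3$ about the axis through the midpoints of $a$ and $d$, through an angle running from $0$ to $\pm2\pi$. After an isotopy that preserves the concentric spheres and fixes $A$, we have $\rho(T')=T$ for one choice of sign, and $\rho$ puts a full twist in $A$. Thus $\tau\rho$, followed by the slide of the feet along $T$, carries $T'$ to $T$ and $A$ to $B_{\pm2}$. The band is $B_2$, because $T'*A$ has slope $(-4,3)$.

Use this diffeomorphism to form the closure. The last move of the loop attaches $B_2$ and the first one undoes it, so together they add a tube to the surface obtained by closing up $T\to T'$. That surface has two components, swept out by $k$ and by $o$, and the tube joins them. The second component is a sphere. It bounds the $3$-ball formed by $a\times D^2$ and the discs $a\times[4,5]$, and this ball misses the first component and the interior of the tube. Hence $\Sigma$ is isotopic to the first component.

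Now cut along the ball $\BB'$ of radius $2$, on which $\tau\rho$ is the identity. Outside it, the concentric spheres and $S\times D^2$ form a sphere bundle over a disc, so
\begin{equation}
\label{rim}
(S^4,\Sigma)\cong\bigl(\BB'\times S^1,(k\cap\BB')\times S^1\bigr)\cup(S^2\times D^2,N).
\end{equation}
Here the gluing preserves the sphere fibers, and $N$ is a two-sheeted braided surface with two branch points, each having the same half twist as its monodromy. For any knot $K$, let $\Sigma_K$ be the surface obtained from \eqref{rim} by tying $K$ in the arc in place of the trefoil, and let $Z_K$ be its exterior.

For the unknot $U$, the height function used in Lemma \ref{crit} presents $\Sigma_U$ with one minimum, two saddles and one maximum, and with every regular cross section an unknot. As in that lemma, $\Sigma_U$ is an unknotted Klein bottle. All the $\Sigma_K$ are Klein bottles with the same normal Euler number, since the first piece of \eqref{rim} has an $S^1$-invariant nonvanishing normal field. An unknotted Klein bottle is determined by its normal Euler number. So if $\Sigma_K$ is unknotted, there is an orientation-preserving diffeomorphism $Z_K\cong Z_U$.

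Next we find a handle decomposition of $Z_K$. A braided surface is determined by its monodromy \cite{rudolph}. Up to orientation, the second piece of \eqref{rim} is therefore fiberwise diffeomorphic to
\[
N=\{(\zeta,\zeta+\zeta^{-1}):\tfrac12\le|\zeta|\le2\}\subset\C P^1\times\Omega,
\]
where $\Omega\subset\C$ is the disc bounded by the ellipse $\{z+z^{-1}:|z|=\frac12\}$. This is a graph over the annulus $P=\{\frac12\le|\zeta|\le2\}$. Scaling the graph down to zero isotopes $N$, relative to its boundary, to the union of $P\times\{0\}$ and the radial segments joining $\partial P\times\{0\}$ to $\partial N$, with corners rounded. The complement of this surface and of $\C P^1\times\{0\}$ is a collar on $(\C P^1\times\partial\Omega)\setminus\partial N$. Restoring the two discs of $(\C P^1\setminus P)\times\{0\}$ adds two $2$-handles, with cores $\{0\}\times\Omega$ and $\{\infty\}\times\Omega$ and with the product framings.

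Over the point $z+z^{-1}$ of $\partial\Omega$, use the fiber coordinate
\[
\xi=\frac{\zeta-z}{1-z\zeta},
\]
in which $\partial N$ is $\{\xi=0,\infty\}$. The identity component of the diffeomorphism group of a twice-marked sphere retracts onto the rotations. We may thus assume that the gluing in \eqref{rim} carries the tori $|\xi|=\mathrm{const}$ to the tori $(\text{meridian of }K)\times S^1$. The two attaching circles are $\xi=-z$ and $\xi=-z^{-1}$. They lie on two of these tori, in the primitive classes $(1,1)$ and $(-1,1)$ with respect to $(\arg\xi,\arg z)$. Along the first circle, the product framing is $\partial\xi/\partial\zeta=1-z^2$, which has winding number zero, while the normal to the torus has winding number one. The framing of this handle therefore differs from the torus framing by $\pm1$. The sign is the same for the second handle, because the involution $\zeta\mapsto\zeta^{-1}$ preserves orientation and $N$, exchanges the handles, and sends $\xi$ to $\xi^{-1}$. Orient $S^4$ so that both signs are $-1$.

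So $Z_K$ is $(S^3\setminus\nu K)\times S^1$ with these two handles attached. In particular $Z_U$ is a genus one Lefschetz fibration over the disc whose two vanishing cycles have intersection number $\pm2$, and $Z_K$ is the result of Fintushel--Stern knot surgery on a regular fiber of $Z_U$.

Such a pair of vanishing cycles is unique up to $SL_2(\Z)$, and it occurs in the elliptic $K3$ surface $X$. Indeed, $X$ has monodromy $(\alpha\beta)^{12}$, for Dehn twists $\alpha,\beta$ about curves meeting once, and Hurwitz moves change $\alpha\beta\alpha\beta\alpha\beta$ to $\alpha\beta\beta\alpha\beta\beta$ and then to $\alpha(\beta^2\alpha\beta^{-2})\beta^4$. Hence $X=Z_U\cup Y$, where $Y$ is the rest of the fibration, and $Z_K\cup Y$ is the knot surgery manifold $X_K$. By \cite{fs}, the Seiberg--Witten invariant of $X_K$ is the Alexander polynomial of $K$, while that of $X$ is $1$. For the trefoil, then, $X_K$ is not diffeomorphic to $X$.

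Suppose that $\Sigma$ were unknotted. With $K$ the trefoil, we would get $X_K\cong Z_U\cup_\phi Y$ for some orientation-preserving diffeomorphism $\phi$ of $\partial Z_U$. This torus bundle has monodromy of trace $-2$, and so has first Betti number one. Its fibration is therefore unique up to isotopy, and we may take $\phi$ to preserve it. Then $X_K$ is a genus one Lefschetz fibration over $S^2$ with $24$ vanishing cycles, all nonseparating. By the theorem of Kas and Moishezon \cite[Theorem 8.1.12]{gs}, every such fibration has total space diffeomorphic to $X$. This contradiction shows that $\Sigma$ is knotted.
\end{proof}

Only one step of \eqref{loop} joins slopes at distance one, and Lemma \ref{crit} requires two. We will create the second with \eqref{trade}, after turning $D_2$ around by the following symmetry.

\begin{Prop}
\label{symmetry}
There is an orientation-preserving mapping class $g$ of $(S,Q)$ that acts on slopes by $(x,y)\mapsto(-y,x)$ and satisfies $g(D_2)=\overline{D_2}$.
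\end{Prop}

\begin{proof}
Let $O$ be a ball neighborhood of the band $A$. Let $M$ be the double cover of $\BB\setminus\operatorname{int}O$ branched along $T*B_2$, with covering involution $\iota$. The two tangles inside $O$ give fillings of the inner boundary torus of $M$ along slopes $s_1$ and $s_2$ at distance one. The results are solid tori $V_1$ and $V_2$ with meridians $m_1=(-4,3)$ and $m_2=(3,4)$. By \eqref{meridian}, the core $K_i\subset V_i$ of each filling has winding number $5$. Observe that
\begin{equation}
\label{five}
m_2\equiv3m_1\pmod 5.
\end{equation}
Neither $K_i$ is a torus knot in $V_i$. For the $(5,q)$ torus knot, the only integral surgeries that give a solid torus are $n=5q\pm1$, and then \eqref{meridian} would give $m_2\equiv\pm m_1\pmod5$.

Gabai \cite{gabai1,gabai2} proves that a knot of nonzero winding number in a solid torus with a nontrivial solid torus surgery is a torus knot or a $1$-bridge braid. In winding number $5$, a $1$-bridge braid is the closure of $\sigma_b\cdots\sigma_1\gamma^q$, where $\gamma=\sigma_4\sigma_3\sigma_2\sigma_1$ and $1\le b\le3$. Up to homeomorphism only $q$ modulo $5$ matters. The permutation of this braid must be a $5$-cycle. Parity forces $b=2$, and for $q\equiv0,2,4$ the permutation has a fixed point, so $q\equiv1$ or $3$. These two cases are mirror images, since $(\sigma_2\sigma_1\gamma)^{-1}=\gamma^{-2}\sigma_4\sigma_3$ is conjugate to $\sigma_2\sigma_1\gamma^{-2}$. Therefore:
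\begin{itemize}
\item[$(\dagger)$] Apart from torus knots, there is, up to homeomorphism, at most one knot of winding number $5$ in a solid torus with a nontrivial solid torus surgery.
\end{itemize}

The braid of $K_1$ is not periodic, since $K_1$ is not a torus knot. It is not reducible, since it permutes a prime number of strands cyclically. So $M$ is hyperbolic by Thurston's theorem, and by the orbifold theorem \cite{blp} we may take $\iota$ to be an isometry. By $(\dagger)$ the pairs $(V_1,K_1)$ and $(V_2,K_2)$ are homeomorphic. Mostow--Prasad rigidity then gives an isometry $u$ of $M$ that preserves each boundary torus and has $u(m_1)=\pm m_2$ and $u(s_1)=\pm s_2$.

The action of $u$ on the homology of the outer torus is an element of $GL_2(\Z)$ of finite order. By \eqref{five}, its reduction modulo $5$ has the eigenvalue $\pm3$, which has order four. Hence this action has order four, determinant one, and square $-1$. It follows that $u$ preserves orientation and acts on the outer torus by $(x,y)\mapsto\pm(-y,x)$. Since the winding number is nonzero, each boundary torus carries $H_1(M;\Q)\cong\Q^2$. So $u^2$ also acts by $-1$ on the inner torus, and $u$ exchanges the slopes $s_1$ and $s_2$.

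We must arrange that $u$ commutes with $\iota$. Let $G$ be the finite group of isometries of $M$ that preserve each boundary torus and act trivially on $H_1(M;\Q)$. We claim that $G$ has odd order. An involution $\psi\in G$ would act on each boundary torus as a nontrivial translation, and so would extend over $V_1$ and $V_2$. By the equivariant loop theorem, such an involution of a solid torus is standard: the quotient is a solid torus, and the action is free unless the translation is by half the meridian. As $m_1\not\equiv m_2\pmod2$, the action is free on some $V_i$. Then $M/\psi$ is a hyperbolic manifold. It is the exterior of a knot of winding number $5$ in $V_i/\psi$, and it has a second solid torus filling. By $(\dagger)$ it is homeomorphic to $M$, which is impossible because it has half the volume. This proves the claim.

The involutions $\iota$ and $u\iota u^{-1}$ both act by $-1$ on $H_1(M;\Q)$, so their product lies in $G$ and has odd order. They are therefore conjugate by a power of that product. After composing $u$ with this element of $G$, we may assume that $u$ commutes with $\iota$.

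Now $u$ descends to a diffeomorphism of $\BB\setminus\operatorname{int}O$ that preserves the branch arcs. Extend it over $O$, and let $g$ be its restriction to $S$. The cobordism $D_2$ is a product outside $O$, and inside $O$ it is the elementary cobordism from $s_1$ to $s_2$. Thus $g(D_2)$ is the same product outside $O$ and the elementary cobordism from $s_2$ to $s_1$ inside. This is $\overline{D_2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Two applications of \eqref{trade} give $W(h)W(h)D_2=D_4EE$. Run this identity backwards and apply $g^{-1}$. By Proposition \ref{symmetry}, we obtain
\begin{equation}
\label{turned}
D_2\,W(h')\,W(h')=E\,E\,D',
\end{equation}
where $h'=g^{-1}h^{-1}g$, and $D'=g^{-1}(\overline{D_4})$ is a single band move. The right side passes through the slopes $(4,-3)$, $(7,-5)$, $(10,-7)$, $(3,10)$. The map $h'$ is a half twist about one of the two arcs of slope $(0,1)$, and it acts on slopes by $(x,y)\mapsto(x,x+y)$.

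Each of the two arcs of slope $(1,1)$ has a half twist $t$ that acts by $(x,y)\mapsto(2x-y,x)$. Since $t(3,4)=(2,3)$ and $\Delta((1,1),(3,4))=1$, the elementary cobordism in \eqref{loop} equals $W(t)$ for \emph{either} choice of arc. The conjugate $t^{-1}ft$ is a half twist about the arc $t^{-1}(d)$, which has slope $(0,1)$, and it too acts by $(x,y)\mapsto(x,x+y)$.

The arc $t^{-1}(d)$ depends on our choice. One choice of $t$ exchanges the points $(0,0)$ and $(1,1)$ of $Q$, and then $t^{-1}(d)$ joins $(0,0)$ to $(0,1)$. The other exchanges $(1,0)$ and $(0,1)$, and then $t^{-1}(d)$ joins $(1,0)$ to $(1,1)$. Both arcs of slope $(0,1)$ occur, so we can choose $t$ with $t^{-1}ft=h'$. By \eqref{slide} and \eqref{turned}, the loop \eqref{loop} is then
\[
D_2\,W(t)\,W(f)\,W(f)=D_2\,W(h')\,W(h')\,W(t)=E\,E\,D'\,W(t).
\]
Permuting cyclically, we see that $\Sigma$ is the closure of
\[
E\,D'\,W(t)\,E\colon\qquad(7,-5)\to(10,-7)\to(3,10)\to(4,-3)\to(7,-5).
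\]
The three intermediate slopes are at distances $1$, $85$ and $1$ from $(7,-5)$. By Lemma \ref{crit}, $\Sigma$ can be taken to have four critical points, with a two-bridge knot of determinant $85$ as its middle cross section. It is smoothly knotted by Proposition \ref{knotted}. Finally, the group of a surface with one minimum is cyclic, so the group of $\Sigma$ is $\Z/2$. Every Klein bottle in $S^4$ with this group is topologically unknotted \cite[Theorem A]{cop}.
\end{proof}

\section{From Klein Bottles to Tori}

A torus or Klein bottle with four critical points can be cut along its middle cross section and reglued by a symmetry of that knot or link. The result again has four critical points. Our example shows that this operation can knot a surface.

\begin{Prop}
The Klein bottle $\Sigma$ is obtained from an unknotted Klein bottle with four critical points by cutting along the middle cross section $(S^3,J)$ and regluing by a diffeomorphism of $(S^3,J)$.
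\end{Prop}

\begin{proof}
Let $t'$ be the half twist that was not chosen in the proof of Theorem \ref{mainthm}, and let $\Sigma'$ be the closure of $ED'W(t')E$. Translation by $(1,0)$ induces a diffeomorphism of $(S,Q)$ that fixes all slopes and exchanges the two arcs of slope $(1,1)$. It carries $W(t)E$ to $W(t')E$. So $\Sigma$ and $\Sigma'$ have the same lower half and diffeomorphic upper halves.

It remains to unknot $\Sigma'$. Comparing endpoints shows that $(t')^{-1}(a)=t^{-1}(d)$, whence $(t')^{-1}h^{-1}t'=h'$. The computation above, with $h^{-1}$ in place of $f$, shows that $\Sigma'$ is the closure of $D_2EW(h^{-1})W(h^{-1})$. After a cyclic permutation, \eqref{trade} turns this loop into $D_0EEE$, which passes through the slopes $(2,3)$, $(1,2)$, $(1,1)$, $(3,4)$, $(2,3)$. Lemma \ref{crit} applies with $p=1$.
\end{proof}

The same regluing makes sense for tori, but our obstruction does not carry over. It relies on the exterior of an unknotted Klein bottle being part of an elliptic surface, and we know of no substitute for the torus. Problem 4.30 of \cite{kirby} is thus left open.

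For Klein bottles, the proof of Proposition \ref{knotted} shows that $\Sigma_K$ is knotted whenever $K$ has nontrivial Alexander polynomial. Our reduction to four critical points is special to the trefoil, but we expect that there are many more examples.

\begin{Conj}
There are infinitely many smooth isotopy classes of Klein bottles in $S^4$ with four critical points.
\end{Conj}

\end{document}
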